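\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exe}{Example}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title[Closed characteristics on generic hypersurfaces]{Infinitely many closed characteristics on generic hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^\infty$-generic closed hypersurface in $\R^{2n}$, for any $n \geq 2$, carries infinitely many closed characteristics. The hypersurface need not be convex, star-shaped or of contact type. Among star-shaped hypersurfaces the conclusion holds on an open and dense set, which extends to all dimensions a theorem proved by Viterbo for even $n$. The main step rules out hypersurfaces that stably have only finitely many closed characteristics, all hyperbolic. It compares the equivariant cohomology of the action functional with the $p$-torsion in that of its $p$-th iterate.
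\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our subject is the Hamiltonian dynamics on an arbitrary compact energy level in $\R^{2n} = \C^n$, where $n \geq 2$. We write $\Omega$ for the standard symplectic form and define Hamiltonian vector fields by $\Omega(X_H, -) = -dH$. A \emph{hypersurface} is always smooth, closed, connected and embedded.

\begin{defn}
A \textbf{defining function} for a hypersurface $M \subset \R^{2n}$ is a smooth function $H$ near $M$ which has $M = H^{-1}(0)$ as a regular level and is negative on the bounded side. A \textbf{closed characteristic} is the image of a periodic orbit of $X_H$ on $M$. It is \textbf{nondegenerate} if $1$ is not an eigenvalue of its linearized return map, and \textbf{hyperbolic} if no eigenvalue has modulus one.
\end{defn}

These notions do not depend on $H$. Three examples indicate the range of behavior.

\begin{exe} \label{exe:ellipsoid}
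An ellipsoid with rationally independent squared axes has exactly $n$ closed characteristics.
\end{exe}

\begin{exe} \label{exe:seifert}
For $n \geq 3$ there are hypersurfaces with no closed characteristic at all. This is due to Ginzburg and Herman; see \cite{Ginzburg}.
\end{exe}

\begin{exe} \label{exe:anosov}
There are hypersurfaces in $\R^4$ with Anosov flow \cite{Beiner}. Thus all closed characteristics may be hyperbolic on an open set of hypersurfaces.
\end{exe}

Herman \cite{Herman} asked whether the flow on a hypersurface can be minimal, and Fish and Hofer \cite{FishHofer} showed that in $\R^4$ it cannot. With the higher-dimensional problem in view, Prasad \cite{PrasadI} used pseudoholomorphic curves to produce an invariant probability measure other than the volume on any hypersurface. The existence of such a measure was first shown by Ginzburg and Niche \cite{GinzburgNiche}.

The invariant sets and measures that one most wants to find are those given by closed characteristics. Examples \ref{exe:ellipsoid} and \ref{exe:seifert} show that they are not always abundant, so the natural question is the following.

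\begin{question} \label{question:main}
Does a $C^\infty$-generic hypersurface in $\R^{2n}$ carry infinitely many closed characteristics?
\end{question}

The answer is known to be yes for convex hypersurfaces \cite{Ekeland} and for star-shaped hypersurfaces when $n$ is even \cite{Viterbo}. In $\R^4$, Prasad \cite{PrasadHigh} found infinitely many closed orbits on almost every compact regular level of a generic Hamiltonian. For general hypersurfaces with $n \geq 3$, the almost existence theorem \cite{HZ, Struwe} gives one closed characteristic generically, and we know of no earlier result that gives more. We answer Question \ref{question:main} in every dimension.

\subsection{Actions and indices} \label{subsec:indices}

Let $\gamma$ be a hyperbolic closed characteristic on $H^{-1}(0)$. It continues to a smooth family $\gamma(E) \subset H^{-1}(E)$ for small $|E|$. Write $T(E)$ for the minimal period and
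$$a(E) = \int_{\gamma(E)} \lambda, \qquad d\lambda = \Omega,$$
for the \emph{action}. Then $a' = T$. The union of the $\gamma(E)$ is an invariant symplectic cylinder $\Sigma$. It has coordinates $(a, \theta)$, with $\theta \in \R/\Z$, in which $\Omega|_\Sigma = da \wedge d\theta$ and $X_H = T^{-1}\partial_\theta$.

\begin{defn}
Choose a symplectic frame of the symplectic normal bundle of $\Sigma$ along $\gamma$ which, together with $(\partial_a, \partial_\theta)$, is homotopic to a constant frame of $\R^{2n}$. The \textbf{index} $\mu(\gamma) \in \Z$ is the Conley--Zehnder index of the linearized flow on the normal bundle in this frame.
\end{defn}

Because $\gamma$ is hyperbolic, its $k$-fold cover has index $k\mu(\gamma)$, and $\mu(\gamma)$ is unchanged by small perturbations.

\subsection{Statement of main theorems}

Give the set of hypersurfaces in $\R^{2n}$ the $C^\infty$ topology. It is locally homeomorphic to a Fr\'echet space, so residual subsets are dense.

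\begin{thm} \label{thm:generic}
Let $n \geq 2$. The hypersurfaces in $\R^{2n}$ that carry infinitely many closed characteristics form a residual set.
\end{thm}

A closed characteristic that is not hyperbolic gives birth to new ones under a small perturbation. The difficulty is the hyperbolic case, which is the content of the next theorem.

\begin{thm} \label{thm:hyperbolic}
Let $n \geq 2$ and let $H$ be a defining function for a hypersurface $M \subset \R^{2n}$. Suppose that $M$ has finitely many closed characteristics $\gamma_1, \ldots, \gamma_N$, all hyperbolic, with actions $a_i$ and indices $\mu_i$. Suppose that for all small $|E|$ their continuations are the only closed characteristics on $H^{-1}(E)$. Then either some $a_i$ is zero, or
$$\mu_i/|a_i| = \mu_j/|a_j| \neq 0$$
for some $i \neq j$.
\end{thm}

\subsection{Applications}

The first consequence returns to the setting of \cite{PrasadI}. It is immediate from Theorem \ref{thm:generic}.

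\begin{cor}
The flow on a $C^\infty$-generic hypersurface in $\R^{2n}$, $n \geq 2$, has infinitely many minimal sets and infinitely many ergodic invariant probability measures.
\end{cor}

Star-shaped hypersurfaces correspond to contact forms for the standard contact structure on $S^{2n-1}$. For these we can replace ``residual'' by ``open and dense''.

\begin{cor} \label{cor:reeb}
Let $n \geq 2$. There is a $C^\infty$-open and dense set of contact forms for the standard contact structure on $S^{2n-1}$ whose Reeb flows have infinitely many simple closed orbits.
\end{cor}

To our knowledge, even the residual form of Corollary \ref{cor:reeb} is new for odd $n$.

\begin{rem}
We do not prove that closed characteristics are generically dense, or that they exist in infinite number on almost every level. Nor do we know whether the alternatives in Theorem \ref{thm:hyperbolic} can occur. The method uses that hypersurfaces in $\R^{2n}$ are displaceable. It says nothing about the Weinstein conjecture or unique ergodicity on general contact manifolds.
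\end{rem}

\subsection{Background on generic existence of closed orbits}

In the $C^2$ topology on hypersurfaces, Question \ref{question:main} is answered by the closing lemma \cite{PughRobinson}. Smooth closing lemmas are available for three-dimensional Reeb flows \cite{Irie} and for rational stable hypersurfaces in dimension four \cite{CEP}. They rest on invariants that are special to those dimensions.

In higher dimensions, the classical strategy is to treat the non-hyperbolic and hyperbolic cases separately. For closed geodesics the hyperbolic case was handled by Hingston \cite{Hingston} and Rademacher \cite{Rademacher}; see \cite{GinzburgGurel} for Hamiltonian diffeomorphisms. For star-shaped hypersurfaces Viterbo \cite{Viterbo} used equivariant Morse inequalities. When $n$ is odd, these inequalities are compatible with a finite collection of hyperbolic orbits of indices $1$ and $2$. Later multiplicity theorems such as \cite{DLLW, CGG24, FanZhao} impose index conditions or draw weaker conclusions about the number of orbits; see also \cite{CGG26}. For a hypersurface that is not of contact type there is a further difficulty, since actions can have either sign.

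Our argument runs as follows. Let $G$ be a smoothed step function, equal to $-1$ inside $M$ and $1$ outside. Let $Y_s$ be the set of loops on which the action functional of $sG$ is at most zero. As $s$ grows, $Y_s$ gains or loses one handle for each iterate of each $\gamma_i$. Displaceability forces the handles coming from $\gamma_i$ to cancel one another, so that $\gamma_i$ contributes a single cohomology class whose degree moves linearly in $s$. If the conclusion of Theorem \ref{thm:hyperbolic} fails, these degrees move apart. The $S^1$-equivariant cohomology of $Y_s$ is then computed by a matrix over $\Z[\frac12][u]$ that changes with $s$ in a triangular way.

We follow one minor of this matrix. The $k$-fold iterate of an orbit multiplies or divides it by $ku$, and this determines how often a large prime $p$ divides it at time $ps$. On the other hand, $Y_s$ is the fixed set of $\Z/p$ in $Y_{ps}$. Consequently $p$ must divide the minor at time $ps$ at least as often as $u$ divides it at time $s$. The first count falls short of the second by at least $(n-1)/2$.

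Several ingredients are borrowed. Grouping orbits by the ratio of index to action goes back to \cite{Ekeland, Viterbo}, and the displacement argument to \cite{HZ}. Localization to the fixed set of $\Z/p$ is used in \cite{Hingston} and, in Floer theory, in \cite{Seidel, Shelukhin, CGG24}. The step that we believe to be new is to measure the order of the $p$-torsion, rather than a rank over $\F_p$.

\subsection{Roadmap}

Section \ref{sec:hyperbolic} proves Theorem \ref{thm:hyperbolic}. Section \ref{sec:generic} deduces Theorem \ref{thm:generic} and Corollary \ref{cor:reeb}. Appendix \ref{sec:reduction} sets up the finite-dimensional reduction of the action functional, which lets us avoid Floer theory. Appendix \ref{sec:equivariant} lists the facts about equivariant cohomology that we use.

\section{Proof of Theorem \ref{thm:hyperbolic}} \label{sec:hyperbolic}

Assume the hypotheses of the theorem. Assume also, for a contradiction, that every $a_i$ is nonzero and that the numbers $\mu_i/|a_i|$ with $\mu_i \neq 0$ are distinct. Write $a_i(E)$ and $T_i(E)$ for the action and period of $\gamma_i(E)$.

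\subsection{The Hamiltonian and its periodic orbits}

Fix a smooth odd function $g_0$ such that $g_0' > 0$ on $(-1,1)$, $g_0 = 1$ on $[1,\infty)$, and $g_0(x) = 1 - e^{-1/(1-x)}$ for $x$ slightly less than $1$. For small $\delta > 0$ put
$$g(E) = g_0(E/\delta), \qquad \psi = g/g' \quad \text{on } (-\delta, \delta).$$

\begin{lem} \label{lem:profile}
If $\delta$ is small enough, then the following hold.
\begin{enumerate}
\item For each $i$, the function $\psi - a_i/T_i$ has exactly one zero $E_i \in (-\delta,\delta)$, and this zero is simple.
\item The number $g(E_i)$ has the sign of $a_i$, and $(g'/T_i)'(E_i)$ has the opposite sign.
\item Put $s_i = T_i(E_i)/g'(E_i)$ and $\rho_i = -\mu_i/s_i$. Then the nonzero $\rho_i$ are distinct.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\psi(E) = \delta\psi_0(E/\delta)$ with $\psi_0 = g_0/g_0'$. As $x \to \pm 1$, one computes that $\psi_0(x) \to \pm\infty$ and $\psi_0'(x) \to +\infty$. In particular a zero exists. At any zero, $\psi_0(E/\delta) = a_i(E)/(\delta T_i(E))$. Hence, as $\delta \to 0$, we have $E/\delta \to \operatorname{sign}(a_i)$ and $\psi'(E) \to \infty$. For small $\delta$ the derivative of $\psi - a_i/T_i$ is therefore positive at every zero, which proves (1).

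We also get $g(E_i) \to \operatorname{sign}(a_i)$. The logarithmic derivative of $g'/T_i$ is $(1 - \psi')/\psi - T_i'/T_i$, and this gives (2). Finally, $s_i = a_i(E_i)/g(E_i) \to |a_i|$, which gives (3).
\end{proof}

Fix such a $\delta$. Let $G$ be the function equal to $g \circ H$ on the shell $\{|H| \leq \delta\}$, to $-1$ inside it, and to $1$ outside it. We regard $G$ as a function on a standard torus $\T = \R^{2n}/\Lambda\Z^{2n}$, with $\Lambda$ so large that the support of $G - 1$ is displaceable by a Hamiltonian diffeomorphism. Fix a point $o \in \T$ near which $G = -1$.

For $s > 0$ let $f_s : V_L \to \R$ be the reduced action functional of $sG$ from Appendix \ref{sec:reduction}. It is invariant under rotation of loops. Here $L$ is the number of Fourier modes, and one value of $L$ serves for any bounded range of $s$. A \emph{normalized} degree or index is the actual one minus $2nL + n$.

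The constant critical points of $f_s$ have values $\pm s$. The others form circles, labeled by triples $(i,k,E)$ with $k \geq 1$ and
\begin{equation} \label{eq:orbit}
s g'(E) = k T_i(E).
\end{equation}
Such a circle consists of $k$-fold covers of $\gamma_i(E)$, and its critical value is
\begin{equation} \label{eq:value}
s g(E) - k a_i(E) = kT_i(E)\big(\psi(E) - a_i(E)/T_i(E)\big).
\end{equation}
This vanishes exactly when $E = E_i$ and $s = ks_i$. We call the numbers $ks_i$ \emph{crossing times}.

\begin{lem} \label{lem:index}
If $E$ is close to $E_i$, then the circle $(i,k,E)$ is Morse--Bott with normalized index
$$d_{i,k} = \begin{cases} -k\mu_i & \text{if } a_i > 0, \\ -k\mu_i - 1 & \text{if } a_i < 0. \end{cases}$$
The negative bundle of $(i,k,E_i)$ is orientable unless $\mu_i$ is odd and $k$ is even, in which case it is not.
\end{lem}

\begin{proof}
The linearized flow splits along the cylinder $\Sigma$ of Section \ref{subsec:indices}, and we apply (A4). The normal part is hyperbolic and contributes $-k\mu_i$. In the frame $(\partial_a, \partial_\theta)$, the tangential part is the shear generated by $\frac12 \tau a^2$, where $\tau$ has the sign of $(g'/T_i)'(E)$. It has nullity one, and contributes $0$ if $\tau < 0$ and $-1$ if $\tau > 0$. Lemma \ref{lem:profile}(2) now gives the formula.

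The negative bundle is $S^1 \times_{\Z/k} W$, where $W$ is the negative space of the Hessian at a point of the circle. A generator of $\Z/k$ acts on $W$ with determinant $(-1)^{\dim W - \dim W^{\Z/k}}$. By (A3), $W^{\Z/k}$ is the negative space of the circle $(i,1,E_i)$ at time $s_i$. The exponent is thus congruent to $d_{i,k} - d_{i,1} = -(k-1)\mu_i$ modulo $2$.
\end{proof}

\subsection{Sublevel sets and handles}

When $s$ is not a crossing time, put
$$Y_s = \big(\{f_s \leq 0\}, \{f_s \leq -\infty\}\big),$$
where $-\infty$ denotes any level below all critical values. By Lemma \ref{lem:stabilization}, its ordinary and equivariant homology in normalized degrees do not depend on $L$. By Lemma \ref{lem:isotopy}, $Y_s$ is constant up to equivariant diffeomorphism between crossing times.

Near $s = ks_i$ the circle $(i,k,E_i)$ persists, and its critical value passes through zero with derivative $g(E_i)$. Just before and just after a crossing time $s^*$, the set $\{f_s \leq 0\}$ is obtained from $\{f_{s^*} \leq -\epsilon\}$ by attaching the equivariant handles of those circles whose value lies in $(-\epsilon, 0)$; see \cite{Wasserman}. So, as $s$ passes $ks_i$, a handle of normalized index $d_{i,k}$ is
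\begin{center}
\emph{attached} if $a_i < 0$, \qquad \emph{removed} if $a_i > 0$.
\end{center}
If several crossings happen at once, we perform the removals and then the attachments one at a time. This produces a sequence of $S^1$-pairs, which we call \emph{stages}. It includes every $Y_s$, and consecutive stages differ by one handle. All of these operations leave the constant loop $o$ fixed.

Call a handle \emph{good} if its negative bundle is orientable. A handle that is not good changes neither the homology nor the equivariant homology when $2$ is invertible. Suppose $Y' \subset Y''$ differ by a good handle of normalized index $d$ and multiplicity $k$. Then $H_*(Y'',Y')$ has rank one in degrees $d$ and $d+1$, and, up to a shift by $d$,
\begin{equation} \label{eq:handle}
H^*_{S^1}(Y'',Y';R) \cong H^*(B(\Z/k);R) = R[u]/(ku)
\end{equation}
for any subring $R \subset \Q$.

\subsection{The cohomology of the stages}

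Write $b_d$ for the Betti number in normalized degree $d$ over a field $\F$ of characteristic other than $2$.

\begin{lem} \label{lem:support}
There is a constant $C$, independent of $\F$, such that for all large $s$ other than crossing times, $\sum_d b_d(Y_s) \leq C$, and $b_d(Y_s) = 0$ unless $|d - \rho_i s| \leq C$ for some $i$.
\end{lem}

\begin{proof}
Let $e$ be the constant of Lemma \ref{lem:displacement} for the support of $G - 1$. We first describe the critical points with value in $[-e-1,e+1]$ for large $s$. They are not constant. By \eqref{eq:value} the number $\psi(E)$ is bounded, so $g'(E)$ is bounded below, and then \eqref{eq:orbit} gives $k \geq cs$ for some $c > 0$. Using \eqref{eq:value} again, together with Lemma \ref{lem:profile}(1), we get $E = E_i + O(1/s)$. Hence $k = s/s_i + O(1)$. By Lemma \ref{lem:profile}(2), $E$ is determined by $i$ and $k$. So these critical points form a bounded number of Morse--Bott circles, with normalized indices $\rho_i s + O(1)$.

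Choose regular values $c_\pm$ with $e \leq \pm c_\pm \leq e + 1$. Apply Lemma \ref{lem:displacement} to $s(G-1)$, whose reduced functional is $f_s - s$. For large $s$, it shows that every class coming from $\{f_s \leq c_-\}$ dies in $\{f_s \leq c_+\}$. The exact sequences of triples then give
$$b_d(Y_s) \leq b_d(\{f_s \leq 0\}, \{f_s \leq c_-\}) + b_{d+1}(\{f_s \leq c_+\}, \{f_s \leq 0\}).$$
The Morse inequalities finish the proof.
\end{proof}

\begin{lem} \label{lem:nonzero}
No $\mu_i$ is zero.
\end{lem}

\begin{proof}
Let $\beta_d$ be the rational equivariant Betti number in normalized degree $d$. It is at most the total ordinary Betti number, so $\chi = \beta_{-2} - \beta_{-1} + \beta_0$ is bounded on the $Y_s$ for large $s$. By \eqref{eq:handle}, a good handle of index $d$ has rational equivariant homology only in degree $d$. Late handles with $\mu_i \neq 0$ therefore do not affect $\chi$.

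Suppose $\mu_i = 0$. All handles of $\gamma_i$ are good. If $a_i < 0$, each one is attached with index $-1$, and so raises $\beta_{-1}$ or lowers $\beta_{-2}$. If $a_i > 0$, each one is removed with index $0$, and so lowers $\beta_0$ or raises $\beta_{-1}$. In every case $\chi$ drops by one. Thus $\chi \to -\infty$, a contradiction.
\end{proof}

For a stage $Y$, let $m_i(Y)$ be the number of good handles of $\gamma_i$ attached since $s = 0$, minus the number removed.

\begin{prop} \label{prop:towers}
There are constants $\kappa_i \in \{-1, 0\}$ with the following property. For every sufficiently late stage $Y$, the module $H^*(Y; \Z[\frac12])$ is free on $N$ generators, of normalized degrees
$$\kappa_i + 2m_i(Y), \qquad i = 1, \ldots, N.$$
\end{prop}

\begin{proof}
The $\rho_i$ are now nonzero and distinct. Fix $i$. By Lemma \ref{lem:index}, the indices of the good handles of $\gamma_i$ form an arithmetic progression. Its step is $-\mu_i$ if $\mu_i$ is even and $-2\mu_i$ if $\mu_i$ is odd. In particular, these indices all have the same parity.

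For an integer $d$ with $d/\rho_i$ large and positive, consider the interval of times $|d - \rho_i s| \leq C + 3$, enlarged slightly so that its ends are not crossing times. By Lemma \ref{lem:support}, $b_d = 0$ at both ends. Within the interval, $b_d$ can only be changed by good handles of $\gamma_i$ of index $d-1$, $d$ or $d+1$. Every such handle has its crossing time in the interval.

Suppose $d$ has the parity of the good indices. Then at most one handle can change $b_d$, so $b_d = 0$ throughout the interval. It follows that if $Y' \subset Y''$ differ by a late good handle of index $d$, the exact sequence of the triple breaks into
\begin{gather*}
0 \to H_{d+1}(Y') \to H_{d+1}(Y'') \to \F \to 0, \\
0 \to \F \to H_{d-1}(Y') \to H_{d-1}(Y'') \to 0.
\end{gather*}
Attaching the handle thus trades a class of degree $d-1$ for one of degree $d+1$, and removing it does the opposite.

Now consider degree $d+1$, where $d$ is a late good index. Since $b_{d+1}$ starts and ends at zero, $d+2$ must also be a good index. Since $b_{d+1}$ is never negative, the handle of index $d$ comes first if the handles are attached, and second if they are removed. Between the two crossings $b_{d+1} = 1$, and in the rest of the interval $b_{d+1} = 0$.

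We conclude that $\mu_i \in \{-1,-2\}$ if $a_i < 0$, and $\mu_i \in \{1,2\}$ if $a_i > 0$. Moreover, each late stage has exactly one class for each $i$. Its degree is $d+1$ if the last good handle of $\gamma_i$ was attached with index $d$, and $d-1$ if it was removed with index $d$. The $m$-th good handle has $k = m$ when $|\mu_i| = 2$, and $k = 2m-1$ when $|\mu_i| = 1$. Lemma \ref{lem:index} then gives the following degrees after $m = |m_i|$ good handles:
$$\begin{array}{c|cccc} \mu_i & -2 & -1 & 1 & 2 \\ \hline \text{degree} & 2m & 2m-1 & -2m & -2m-1 \end{array}$$
Each has the form $\kappa_i + 2m_i$ with $\kappa_i \in \{-1,0\}$. The Betti numbers are the same for all $\F$ of characteristic other than $2$, so the cohomology over $\Z[\frac12]$ is free.
\end{proof}

\subsection{A distinguished minor}

From here on degrees are not normalized. Fix $s$ that is not a rational multiple of any $s_i$. Take it so large that at $Y_s$ and at all later stages, Proposition \ref{prop:towers} applies and the $N$ degrees keep a fixed order, with gaps larger than $4$. Next fix $L \geq s\|\nabla^2 G\|_\infty$. The normalized degrees at time $s'$ are $O(s')$. So we can take $L$ large enough that, for every $p \geq 1$, the actual degrees in $V_{pL}$ exceed $5$ at all stages between $s$ and $ps$.

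For such a stage $Y$, let $\widehat Y$ be the pair obtained by adding the point $o$ to the second member of $Y$. Its cohomology has the generators $e_1, \ldots, e_N$ of Proposition \ref{prop:towers}, and one more generator $e_0$ of degree $1$. We order the generators by degree. Let $D$ be the matrix of the differential in the minimal model (B1) of $\widehat Y$, with columns indexed by the even generators and rows by the odd ones.

Let $r$ be the rank of $D$ over $\Q(u)$. For sets $I$ of rows and $K$ of columns, both of size $r$, the minor $D_{I,K}$ is a constant multiple of $u^{j(I,K)}$, where
\begin{equation} \label{eq:degree}
2j(I,K) = r + \sum_{i \in K} \deg e_i - \sum_{i \in I} \deg e_i.
\end{equation}
Write $K' \leq K$ if each element of $K'$ is at most the corresponding element of $K$ when both sets are listed in order. Call $(I,K)$ \emph{extremal} if $D_{I,K} \neq 0$, and $D_{I',K'} = 0$ for every other pair with $I' \geq I$ and $K' \leq K$.

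\begin{lem} \label{lem:minor}
Let $Y' \subset Y''$ be consecutive stages as above, and work over $R = \Z_{(p)}$ with $p$ odd. Their matrices $D'$ and $D''$ have the same rank and the same extremal pairs. Let $(I,K)$ be extremal. If the stages differ by a good handle of $\gamma_i$ with multiplicity $k$, then up to a unit of $R$,
$$D''_{I,K} = \begin{cases} ku\, D'_{I,K} & \text{if } i \in K, \\ (ku)^{-1} D'_{I,K} & \text{if } i \in I, \\ D'_{I,K} & \text{otherwise.} \end{cases}$$
If the handle is not good, the two minors agree up to a unit.
\end{lem}

\begin{proof}
Restriction gives a chain map $\Psi$ from the minimal model of $\widehat Y''$ to that of $\widehat Y'$. For reasons of degree, it sends each generator to a combination of the corresponding generator and lower ones. Modulo $u$ it is the restriction map on ordinary cohomology. Hence its diagonal entries are units, except that for a good handle of $\gamma_i$ the $i$-th entry has the form $cu$ with $c \in R$.

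The differentials lower the order of the generators. So the cone of $\Psi$ is filtered by that order, and its only graded piece that is not acyclic is the cone of $cu : R[u] \to R[u]$. Comparing with \eqref{eq:handle} shows that $c$ is $k$ times a unit.

We therefore have $D'' = A^{-1}D'B$, where $A$ and $B$ are the odd and even parts of $\Psi$. They are triangular and invertible over $\Q(u)$. By the Cauchy--Binet formula, $D''_{I,K}$ is a combination of the minors $D'_{I',K'}$ with $I' \geq I$ and $K' \leq K$. The coefficient of $D'_{I,K}$ is $\prod_{l \in K} B_{ll} / \prod_{l \in I} A_{ll}$. The same holds with the roles of $D'$ and $D''$ reversed, and all the claims follow.
\end{proof}

Now let $D$ be the matrix of $\widehat Y_s$ in $V_L$ over $\Z[\frac12]$. Among its nonzero $r \times r$ minors choose one,
$$D_{I,K} = c\,u^J,$$
with $J$ as small as possible. By \eqref{eq:degree}, the pair $(I,K)$ is extremal.

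\begin{lem} \label{lem:row}
We have $r \geq 1$ and $0 \in I$.
\end{lem}

\begin{proof}
By (A3), the fixed set of $S^1$ in $Y_s$ is the pair $(\{G \leq 0\}, \emptyset)$. Localization (B4) shows that the restriction $H^*_{S^1}(Y_s;\Q) \to H^*_{S^1}(o;\Q)$ becomes onto after inverting $u$. The class of $e_0$ is the image of $1$ under the connecting map, so it vanishes after inverting $u$. Thus $e_0$ lies in the image of $D$ over $\Q(u)$. Since $D_{I,K} \neq 0$, projection to the rows in $I$ is injective on this image. So $0 \in I$.
\end{proof}

Put $m_i = m_i(Y_s)$ and
$$v = nL + \sum_{i \in K} m_i - \sum_{i \in I \setminus \{0\}} m_i.$$
We have $\deg e_0 = 1$ and $\deg e_i = 2nL + n + \kappa_i + 2m_i$ for $i \geq 1$. Since $\kappa_i \in \{-1,0\}$, equation \eqref{eq:degree} gives
\begin{equation} \label{eq:gap}
2J - 2v = n + (r-1) + \sum_{i \in K} \kappa_i - \sum_{i \in I \setminus\{0\}} \kappa_i \geq n - 1 > 0.
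\end{equation}

\subsection{Two computations of the $p$-torsion}

Choose an odd prime $p$ that does not divide $c$ and is larger than every $s/s_i$. Work over $R = \Z_{(p)}$, and let $v_p$ be the $p$-adic valuation. Consider the pair $\widehat Y_{ps}$ in $V_{pL}$. Let $\ell$ be the length of the torsion submodule of $H^j_{S^1}(\widehat Y_{ps}; R)$ for a large odd $j$. The following two lemmas give $J \leq \ell \leq v$. This contradicts \eqref{eq:gap} and proves Theorem \ref{thm:hyperbolic}.

\begin{lem}
We have $\ell \leq v$.
\end{lem}

\begin{proof}
We follow the valuation of the coefficient of the minor $(I,K)$. For $\widehat Y_s$ in $V_L$ it is $v_p(c) = 0$.

First pass from $V_L$ to $V_{pL}$ at time $s$. The minimal model of $\widehat Y_s$ is the cone of the restriction map from the minimal model of $Y_s$ to $R[u] = H^*_{S^1}(o;R)$. By Lemma \ref{lem:stabilization}, the model of $Y_s$ is only shifted by an even degree, while the restriction map is multiplied by $\pm\prod_{L < l \leq pL} (lu)^n$. So the row of $e_0$ is multiplied by this factor, and $(I,K)$ stays extremal. By Lemma \ref{lem:row}, the valuation becomes
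$$n\, v_p\big((pL)!/L!\big) = nL.$$

Next pass through the stages from $s$ to $ps$, applying Lemma \ref{lem:minor} at each step. The handles of $\gamma_i$ that occur have $s < ks_i < ps$. Those with $p \mid k$ have $k = pk'$ with $k's_i < s$. Every such $k'$ occurs, and $v_p(k) = 1$, because $p > s/s_i$. As $p$ is odd, the handle with multiplicity $pk'$ is good exactly when the one with multiplicity $k'$ is. So the sum of $v_p(k)$ over the good handles of $\gamma_i$ that occur is $|m_i|$. They are attached if $m_i > 0$ and removed if $m_i < 0$. The valuation therefore changes by $m_i$ if $i \in K$, and by $-m_i$ if $i \in I$.

At time $ps$ the minor is thus nonzero, of maximal size, and has valuation $v$. Now apply (B5).
\end{proof}

\begin{lem}
We have $\ell \geq J$.
\end{lem}

\begin{proof}
By (A3), the fixed set of $\Z/p$ in $\widehat Y_{ps} \subset V_{pL}$ is $\widehat Y_s \subset V_L$, with the circle acting through the $p$-th power map. By (B4), the two pairs have the same equivariant cohomology over $R$ in large degrees. By (B3), the matrix of the fixed set is $D(pu)$. Every nonzero $r \times r$ minor of $D$ is divisible by $u^J$, so every $r \times r$ minor of $D(pu)$ is divisible by $p^J$. Now apply (B5).
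\end{proof}

\begin{rem}
For a circle in $\R^2$ we have $N = 1$, $\mu_1 = 2$ and $\kappa_1 = -1$. In that case $J = \ell = v$, as \eqref{eq:gap} allows when $n = 1$.
\end{rem}

\section{Proofs of Theorem \ref{thm:generic} and Corollary \ref{cor:reeb}} \label{sec:generic}

We use the following standard perturbation.

\begin{lem} \label{lem:perturbation}
Let $\gamma \subset M$ be a closed characteristic with linearized return map $P$. There is a smooth family of hypersurfaces $M_{P'}$, for $P'$ near $P$ in $\mathrm{Sp}(2n-2)$, such that $M_P = M$ and $\gamma$ is a closed characteristic of $M_{P'}$ with linearized return map $P'$.
\end{lem}

\begin{proof}
Near a point of $\gamma$ take Darboux coordinates $(x,t,E) \in \R^{2n-2} \times \R^2$ in which $M = \{E = 0\}$ and $\gamma = \{x = 0,\ E = 0\}$. Replace $M$ by the graph $E = \beta(t)h(x)$. Here $\beta$ is a bump function of integral one, and $h$ is a small quadratic form times a fixed cutoff. This composes the return map with the time-one map of $\pm h$.
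\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

Let $\mathcal{O}_m$ be the set of hypersurfaces with at least $m$ nondegenerate closed characteristics. It is open by the implicit function theorem, so it suffices to show that it is dense.

Suppose that a nonempty open set $\mathcal{U}$ misses $\mathcal{O}_m$. Choose $M \in \mathcal{U}$ with the largest possible number $N$ of nondegenerate closed characteristics. Shrink $\mathcal{U}$ around $M$ so that they continue to distinct nondegenerate closed characteristics $\gamma_1, \ldots, \gamma_N$ on every member of $\mathcal{U}$.

\emph{No member of $\mathcal{U}$ has any other closed characteristic.} If one did, Lemma \ref{lem:perturbation} would make it nondegenerate, and we would have $N+1$.

\emph{Every $\gamma_i$ is hyperbolic on every member of $\mathcal{U}$.} Suppose that its linearized return map $P$ has an eigenvalue of modulus one. If this eigenvalue is not real, then $P$ acts as a rotation on an invariant plane. A small rotation of that plane preserves the restriction of the symplectic form, so it extends to a symplectic map near the identity. By Lemma \ref{lem:perturbation} we may therefore assume that $1$ is an eigenvalue of $P^k$ for some $k$.

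Let $\Phi_t$ be the return map on $M_{P_t}$, where $P_t = e^{it}P$ and $|t|$ is small. Choose local generating functions $S_t$ for $\Phi_t^k$, depending smoothly on $t$. Their critical points are the fixed points of $\Phi_t^k$ near the origin. The path $P_t^k$ is a product of positive paths, hence is positive. So the $t$-derivative of the Hessian of $S_t$ at the origin is definite on the kernel of the Hessian of $S_0$, and this kernel is nonzero. The origin is thus a nondegenerate critical point for small $t \neq 0$, with different Morse indices for $t > 0$ and $t < 0$.

Local homology is constant in a family of uniformly isolated critical points \cite{GromollMeyer}. So $\Phi_t^k$ has other fixed points arbitrarily near the origin for some small values of $t$. These give an additional closed characteristic, which we have excluded.

\emph{The actions can be varied independently.} Let $H$ be a defining function for $M$. On the hypersurface $\{H = \epsilon h\}$, the derivative of the action $a_i$ at $\epsilon = 0$ is $\int_{\gamma_i} h\,dt$. The $\gamma_i$ are disjoint, so these $N$ numbers can be prescribed arbitrarily. The indices $\mu_i$ are locally constant. Hence some $M' \in \mathcal{U}$ has all $a_i \neq 0$, and has distinct ratios $\mu_i/|a_i|$ among those $i$ with $\mu_i \neq 0$. The nearby levels of a defining function for $M'$ lie in $\mathcal{U}$. This contradicts Theorem \ref{thm:hyperbolic}. \qed

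\subsection{Proof of Corollary \ref{cor:reeb}}

Let $\mathcal{V}$ be a nonempty path-connected open set of contact forms, viewed as star-shaped hypersurfaces. We must find a nonempty open subset on which there are infinitely many closed characteristics.

Suppose first that some member has a closed characteristic that is not hyperbolic. This case is classical. After a small perturbation, the return map has a nontrivial center manifold on which it satisfies the nonresonance and twist conditions of the Birkhoff--Lewis theorem \cite{Takens}. These conditions are open, and they imply that the orbit is a limit of other closed orbits; see \cite{Moser} and \cite[Section 3.3]{Klingenberg}.

Suppose instead that all closed characteristics on all members of $\mathcal{V}$ are hyperbolic. Along a smooth path of contact forms in $\mathcal{V}$, each closed Reeb orbit continues locally. Its period equals its action, so the logarithmic derivative of the period is bounded. By compactness, and since all covers of all orbits are nondegenerate, the orbit continues uniquely along the whole path and stays simple. The number of closed characteristics, finite or infinite, is therefore constant on $\mathcal{V}$. By Theorem \ref{thm:generic} it is infinite. \qed

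\appendix

\section{The reduced action functional} \label{sec:reduction}

We recall the saddle point reduction of Amann, Conley and Zehnder \cite{AmannZehnder, CZ83}. A contractible loop in $\T$ has the form $x(t) = x_0 + \sum_{j \neq 0} e^{2\pi i jt}x_j$ with $x_0 \in \T$ and $x_j \in \C^n$. For a smooth Hamiltonian $F : \R/\Z \times \T \to \R$ put
$$\mathcal{A}_F(x) = Q(x) + \int_0^1 F(t,x(t))\,dt, \qquad Q(x) = -\pi\sum_j j|x_j|^2 = -\int x^*\lambda.$$
Let $V_L$ be the space of loops with $x_j = 0$ for $|j| > L$, and suppose that $\|\nabla^2F\|_\infty < 2\pi(L+1)$. Then $\mathcal{A}_F$ is uniformly concave in the modes $j > L$ and uniformly convex in the modes $j < -L$. So for each $\xi \in V_L$, the function $y \mapsto \mathcal{A}_F(\xi + y)$ of the modes $|j| > L$ has a unique critical point $y(\xi)$. It depends smoothly on $\xi$ and $F$, by the implicit function theorem in the Sobolev space $H^1$. The \emph{reduced action functional} is
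$$f_F : V_L \to \R, \qquad f_F(\xi) = \mathcal{A}_F(\xi + y(\xi)).$$
It has the following properties.

\begin{enumerate}
\item[(A1)] Its critical points correspond to the contractible $1$-periodic orbits of $F$, and its critical values are their actions. The difference $f_F - Q$ is bounded and has bounded gradient.
\item[(A2)] We have $|f_F - f_{F'}| \leq \|F - F'\|_\infty$, and $f_{F+c} = f_F + c$ for constants $c$.
\item[(A3)] If $F$ is autonomous, then $f_F$ is $S^1$-invariant and equals $F$ on constant loops. The map $x(t) \mapsto x(kt)$ identifies $V_{\lfloor L/k\rfloor}$ with the fixed set of $\Z/k$ in $V_L$, and pulls $f_F$ back to $kf_{F/k}$.
\item[(A4)] The nullity of a critical point is the dimension of the fixed space of the linearized time-one map. Its Morse index minus $2nL + n$ depends only on the path of linearized maps. This normalized index is additive under direct sums. It is invariant under homotopies with constant nullity, and under null-homotopic changes of frame. For a nondegenerate path it is minus the Conley--Zehnder index. For a small quadratic Hamiltonian on $\R^{2m}$ with Morse index $j$, it is $j - m$.
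\end{enumerate}
Property (A3) follows from the uniqueness of $y(\xi)$. For (A4) see \cite{CZ84, Long}.

\begin{lem} \label{lem:isotopy}
Let $f_\sigma$, $\sigma \in [0,1]$, be a smooth family of functions on $V_L$. Suppose that $|\nabla f_\sigma| \to \infty$ at infinity, uniformly in $\sigma$, and that $|\partial_\sigma f_\sigma| \leq C(1 + |\nabla f_\sigma|)$. Given finitely many values $c$ that are regular for every $f_\sigma$, there is an isotopy carrying each $\{f_0 \leq c\}$ to $\{f_\sigma \leq c\}$. It is equivariant if the $f_\sigma$ are invariant, and it is supported near the given levels.
\end{lem}

\begin{proof}
Integrate the bounded vector field $-\chi(f_\sigma)\,\partial_\sigma f_\sigma \nabla f_\sigma/|\nabla f_\sigma|^2$, where $\chi$ is a cutoff equal to $1$ near the given values.
\end{proof}

\begin{lem} \label{lem:stabilization}
Let $F$ be autonomous, let $L < L'$, and let $W$ be the sum of the modes $L < j \leq L'$. Let $c$ be a regular value. The pair $(\{f_F \leq c\}, \{f_F \leq -\infty\})$ in $V_{L'}$ is equivariantly homotopy equivalent to the product of the corresponding pair in $V_L$ with $(D(W), S(W))$. A critical point $o$ of $F$ with $F(o) < c$ corresponds to $(o,0)$.

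In particular the equivariant cochain complexes are related by the Thom isomorphism, and restriction to $o$ is multiplied by the Euler class $\pm\prod_{L < j \leq L'}(ju)^n$ of $W$.
\end{lem}

\begin{proof}
Write $f$ and $f'$ for the functionals on $V_L$ and $V_{L'}$. Write points of $V_{L'}$ as $(\xi,\eta)$ with $\xi \in V_L$. In the variable $\eta$, the function $f'$ is uniformly concave in the positive modes and uniformly convex in the negative ones. Its critical point $\eta(\xi)$ is bounded, has bounded derivative, and satisfies $f'(\xi,\eta(\xi)) = f(\xi)$. Put
$$f_\sigma(\xi,\eta) = (1-\sigma)f'(\xi, \eta + \eta(\xi)) + \sigma\big(f(\xi) + Q(\eta)\big).$$
For each $\sigma$ and $\xi$, the only critical point in $\eta$ is $\eta = 0$, where the value is $f(\xi)$. So the critical values do not depend on $\sigma$. We also have $\partial_\sigma f_\sigma = O(1 + |\eta|)$, and $|\nabla f_\sigma|$ grows linearly at infinity. By Lemma \ref{lem:isotopy} we may replace $f'$ by $f(\xi) + Q(\eta)$. For this function the statement is the standard description of the sublevel sets of a sum with a nondegenerate quadratic form, whose negative space here is $W$.
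\end{proof}

\begin{lem} \label{lem:displacement}
Let $B \subset \T$ be a displaceable compact set. There is $e > 0$ with the following property. Let $F$ be an autonomous Hamiltonian supported in $B$, and let $c_\pm$ be regular values of $f_F$ with $c_- + 2e \leq c_+ < -e$. Then for large $L$ and any coefficients, the map
$$H_*(\{f_F \leq c_-\}, \{f_F \leq -\infty\}) \to H_*(\{f_F \leq c_+\}, \{f_F \leq -\infty\})$$
is zero.
\end{lem}

\begin{proof}
Let $F_0$ be a Hamiltonian, supported in the times $t \in (\frac12,1)$, whose time-one map displaces $B$. Choose $e$ larger than $\|F_0\|_\infty$ and than the absolute values of the actions of its contractible $1$-periodic orbits. Let $\beta(t) \geq 0$ be supported in $(0,\frac12)$ with integral one.

The Hamiltonians $(1 - \sigma + \sigma\beta)F$ all have the same critical values, since their orbits differ only by reparametrization. By Lemma \ref{lem:isotopy} we may replace $F$ by $\beta F$. The $1$-periodic orbits of $\beta F + F_0$ start outside $B$, so they are those of $F_0$, with the same actions. Hence $f_{\beta F + F_0}$ has no critical value below $-e$. By (A2),
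$$\{f_{\beta F} \leq c_-\} \subset \{f_{\beta F + F_0} \leq c_- + e\} \subset \{f_{\beta F} \leq c_+\}.$$
The middle set has no homology relative to the level $-\infty$, because $c_- + e < -e$.
\end{proof}

\section{Equivariant cohomology} \label{sec:equivariant}

Let $R$ be $\Z[\frac12]$, $\Z_{(p)}$ or $\Q$, and write $H^*(BS^1;R) = R[u]$ with $\deg u = 2$. All of our pairs have the equivariant homotopy type of finite $S^1$-CW pairs. A cocycle representing $u$ makes the cochains of the Borel construction of a pair $Y$ into a differential graded $R[u]$-module. We use the following standard facts; see \cite{AlldayPuppe} for minimal models and localization.

\begin{enumerate}
\item[(B1)] \emph{Minimal models.} Suppose that $H^*(Y;R)$ is free. Then this module is quasi-isomorphic to $H^*(Y;R) \otimes R[u]$, with an $R[u]$-linear differential of degree one that is divisible by $u$. This \emph{minimal model} is unique up to isomorphism and is compatible with enlarging $R$.

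\item[(B2)] \emph{Maps.} An equivariant map of such pairs induces an $R[u]$-linear chain map of minimal models. Modulo $u$ it is the induced map on ordinary cohomology. For an inclusion, its cone computes the relative equivariant cohomology, up to a shift.

\item[(B3)] \emph{Change of speed.} Precompose the action with $z \mapsto z^p$. This pulls the Borel construction back by a self-map of $BS^1$ sending $u$ to $pu$. By the Eilenberg--Moore theorem, the new minimal model is obtained by substituting $pu$ for $u$ in the differential.

\item[(B4)] \emph{Localization.} In all large degrees, restriction gives isomorphisms
$$H^*_{S^1}(Y;\Q) \cong H^*_{S^1}(Y^{S^1};\Q), \qquad H^*_{S^1}(Y;\Z_{(p)}) \cong H^*_{S^1}(Y^{\Z/p};\Z_{(p)}).$$
Indeed, outside the fixed set in question the isotropy groups are finite, with order invertible in the coefficients. The relative equivariant cohomology is then that of a finite-dimensional orbit space.

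\item[(B5)] \emph{Torsion.} Let $R = \Z_{(p)}$. Let $D$ be the matrix of the differential from the even to the odd generators of a minimal model, and let $r$ be its rank. In large odd degrees, the torsion of $H^*_{S^1}(Y;R)$ is the torsion of the cokernel of $D|_{u=1}$. By the Smith normal form, its length is the least $p$-adic valuation of a nonzero $r \times r$ minor of $D|_{u=1}$.
\end{enumerate}

\end{document}
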